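# Critical first-passage percolation beyond two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-passage percolation on $\mathbb Z^d$ when the bonds of weight zero are critical. In every dimension we prove that the expected passage time grows at most logarithmically, and we extend the planar upper bound of Damron, Lam and Wang for the time to leave a box. For high-dimensional models we find the almost sure asymptotics of this time, which has order $\log\log n$ for Bernoulli weights. The proofs count vacant pivotal bonds along an exploration of the cluster.

*MSC 2020.* 60K35, 82B43.

## 1. Introduction

In first-passage percolation each bond of a lattice carries a random weight, and the distance between two vertices is the least total weight of a path joining them. The bonds of weight zero decide the large-scale behavior. Distances grow linearly when these bonds are subcritical, and are tight when they are supercritical [5, 18]. The *critical* case asks how cheaply critical clusters can be strung together. In the plane it is well understood, because dual circuits surround the origin on every scale. Nothing is known to replace these circuits when $d\ge3$, and there the order of growth has remained open.

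We show that the planar logarithmic bound holds in all dimensions. In high dimensions we identify the growth exactly, for every critical weight distribution. The limiting constant is the same for all $d\ge8$, and different for $d=7$.

**The method.** Heydenreich, van der Hofstad, Hulshof and Miermont [16] use the number of pivotal bonds of a connection as a time variable. They resolve the two-point function by this number, and advance time by removing the cluster in front of a pivotal bond and factorizing.

Our setting has a similar count, of *vacant* pivotal bonds. If $n$ vacant bonds are needed to join two points, then each vacant bond on an optimal path is pivotal for the event that $n-1$ suffice. In [16] the effect of the removed cluster is computed by a lace expansion, which requires high dimensions. We use a martingale whose increments are probabilities of being pivotal. This works on any graph.

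**The model.** Let $d\ge2$ and $L\ge1$. The bonds are the pairs $\{x,y\}\subset\mathbb Z^d$ with $0<\|x-y\|_1\le L$, so that $L=1$ is the nearest-neighbor lattice. Give the bonds independent uniform labels $U_b\in[0,1]$. A bond is *$p$-occupied* if $U_b\le p$, and *$p$-vacant* otherwise. When $p$ is not mentioned it equals the critical value $p_c$. We write $\mathcal C(v)$ for the cluster of $v$, and $\tau_p(x,y)=\mathbb P_p(x\leftrightarrow y)$.

Let $F$ be a distribution function on $[0,\infty)$ with
$$F(0)=p_c.$$
The weights are $t_b=F^{-1}(U_b)$, where $F^{-1}(u)=\inf\{t\ge0:F(t)\ge u\}$. Thus $t_b=0$ exactly when $b$ is occupied. The weights are *Bernoulli* if $t_b\in\{0,1\}$. Let $T(A,B)$ be the infimum of the total weights of paths from $A$ to $B$. With $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$, put
$$T_n=T(0,\Lambda_n^c),\qquad T_\infty=\lim_{n\to\infty}T_n.$$
The distribution enters our results through the bounded nondecreasing function
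$$a(\varepsilon)=F^{-1}\big(p_c+(\varepsilon\wedge\varepsilon_0)\big),\qquad \varepsilon_0=(1-p_c)/2.$$

Only our high-dimensional results use the following assumption.

**Assumption T** [Mean-field decay]. *We have $d>6$ and $\tau_{p_c}(0,x)\asymp(|x|\vee1)^{2-d}$.*

It holds for $L=1$ and $d\ge11$ [12, 14], and for $d>6$ and $L$ large [15].

**Earlier work.** In the plane, Chayes, Chayes and Durrett [8] proved logarithmic growth for Bernoulli weights. Zhang [23] showed that $T_\infty$ can be finite or infinite, depending on $F$. Damron, Lam and Wang [10] proved, under a moment condition, that $\mathbb ET_n\asymp\sum_{k\le\log_2n}a(2^{-k})$.

For $d\ge3$ and Bernoulli weights, Chayes [9] proved that $T(0,ne_1)=n^{o(1)}$. Kesten [19] remarked that the argument gives $\exp(C\sqrt{\log n})$. We know of no later improvement, and the critical case in $d\ge 3$ is discussed as open in [5]. On trees, Bramson [7] found $\log\log n$ growth and a criterion for finiteness.

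### 1.1. Main results

**Theorem 1.1** [Logarithmic bound]. *Let $d\ge2$ and $\mathbb Et_b<\infty$. Then, for all $x\in\mathbb Z^d$,*
$$\mathbb ET(0,x)\le C\log(2+|x|).$$

**Theorem 1.2** [Exit times for general weights]. *Let $d\ge2$.*

*(a) If the weights are bounded, then for all $n\ge1$,*
$$\mathbb ET_n\le C+C\sum_{1\le k\le\log_2n}a(2^{-k}).$$

*(b) For arbitrary $F$, if $\sum_ka(2^{-k})<\infty$, then $T_\infty<\infty$ almost surely.*

Both theorems are sharp in the plane, by [8, 10]. In high dimensions the growth is much slower. Define
$$\kappa=\begin{cases}3/2,&d=7,\\2,&d\ge8,\end{cases}\qquad I(n)=\int_1^{\log n}a(e^{-u})\,\frac{du}{u}.$$

**Theorem 1.3** [High-dimensional asymptotics]. *Suppose that Assumption T holds. If $I(\infty)<\infty$, then $T_\infty<\infty$ almost surely. If $I(\infty)=\infty$, then*
$$\lim_{n\to\infty}\frac{T_n}{I(n)}=\frac1{\log\kappa}\qquad\text{almost surely.}$$
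*In particular, $T_n/\log\log n\to1/\log\kappa$ for Bernoulli weights.*

### 1.2. Further results

Let $N_p(A,B)$ be the least number of $p$-vacant bonds on a path from $A$ to $B$. Theorem 1.1 rests on the following inequality.

**Theorem 1.4** [Poisson domination]. *Let $p\in(0,1)$, and let $A,B$ be finite nonempty sets of vertices in a connected, locally finite graph. Then $N_p(A,B)$ is stochastically dominated by a Poisson variable with mean $-\log\mathbb P_p(A\leftrightarrow B)$.*

The mean cannot be multiplied by a constant smaller than one, as a single bond with $p$ near $1$ shows. The BK inequality gives only a geometric bound, with mean $1/\mathbb P_p(A\leftrightarrow B)-1$.

**Corollary 1.5** [The subcritical time constant]. *For $d\ge2$ and $0<p<p_c$, the time constant is at most the inverse correlation length:*
$$\lim_{n\to\infty}\frac1n\mathbb EN_p(0,ne_1)\le-\lim_{n\to\infty}\frac1n\log\tau_p(0,ne_1).$$

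*Proof.* Take expectations in Theorem 1.4 and divide by $n$. Both limits exist by subadditivity. ∎

### 1.3. Discussion

*Dimension seven.* A cluster of diameter $r$ has about $r^4$ vertices. For $d>8$ their neighbors give nearly independent chances to reach distance $r'$, each with probability about $r'^{-2}$. For $d=7$ the whole surrounding box gives only about $r^3$ chances. One vacant bond therefore raises the diameter to about $r^2$ in the first case and $r^{3/2}$ in the second.

*What remains open.* For $3\le d\le6$ we prove upper bounds only. We also expect the point-to-point time $T(0,x)$ to be asymptotically twice the exit time in Theorem 1.3, in probability, but we do not prove this.

*Borrowed ideas.* Exploration martingales go back to [2], and the comparison of variance with pivotality is familiar from [22]. Sprinkling along an exploration appears in [13]. The second-moment bound in Section 5 is the easy half of the capacity estimates in [4]. The change of measure in Section 6 is in the spirit of [21].

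### 1.4. Overview

Section 2 reduces Theorem 1.3 to two propositions. Section 3 introduces the martingale and proves Theorems 1.4 and 1.1. Section 4 proves Theorem 1.2. Sections 5 and 6 prove the two propositions. Sections 3 and 4 do not use Assumption T.

### 1.5. Notation

We write $|x|=\|x\|_\infty$, $\langle x\rangle=|x|\vee1$ and $\Lambda_r(x)=x+\Lambda_r$. The degree of the lattice is $\Omega$. A bond *touches* a set $R$ if it has an endpoint in $R$, and $R^+$ is $R$ together with all its neighbors. The constants $c,C$ may depend on $d,L,F$ and on the parameter $\eta$ below. A function of $s$ is *negligible* if it is $O(s^{-M})$ for every $M$.

## 2. Outline of the proof of Theorem 1.3

We use four known consequences of Assumption T. For $s,r,\lambda\ge1$ and $p\le p_c$,
$$\mathbb P(|\mathcal C(0)|\ge s)\asymp s^{-1/2},\tag{2.1}$$
$$\mathbb P(0\leftrightarrow\Lambda_r^c)\le Cr^{-2},\tag{2.2}$$
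$$\tau_p(0,x)\le C\exp\big(-c\sqrt{p_c-p}\,|x|\big),\tag{2.3}$$
$$\mathbb P\big(|\mathcal C(0)\cap\Lambda_r|\ge\lambda r^4\big)\le Cr^de^{-c\lambda}.\tag{2.4}$$
These are from [6], [20], [17, Theorem 1.1] and [1, 20], respectively. In particular, all critical clusters are finite.

Fix $\eta\in(0,1/30)$, so that $\kappa-12\eta>1$. Call a cluster of size $s$ *fertile* if a bond with label at most $p_c+s^{-\eta}$ joins it to another cluster, of size at least $s^{\kappa-12\eta}$.

**Proposition 2.1** [Large clusters have larger neighbors]. *Under Assumption T, the probability that $\mathcal C(0)$ has size $s$ and is not fertile is negligible in $s$.*

Let $K_j=\{x:N_{p_c}(0,x)\le j\}$.

**Proposition 2.2** [Growth of balls]. *Under Assumption T, almost surely there is $\Gamma<\infty$ such that $|x|\le\exp(\Gamma(\kappa+\eta)^j)$ for all $j\ge0$ and $x\in K_j$.*

*Proof of Theorem 1.3 subject to Propositions 2.1 and 2.2.* The function $v\mapsto a(\exp(-e^v))$ is bounded and nonincreasing, and $I(n)$ is its integral over $[0,\log\log n]$. Hence, for fixed $\gamma>1$, $\Gamma>0$ and $\Gamma'\in\mathbb R$,
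$$\sum_{0\le k\le\log_\gamma\log n+\Gamma'}a\big(e^{-\Gamma\gamma^k}\big)=\frac{I(n)}{\log\gamma}+O(1).\tag{2.5}$$

*Upper bound.* Put $\gamma=\kappa-12\eta$. Call a cluster $\mathcal C$ *near* if it contains a vertex $v$ with $|v|\le|\mathcal C|^2$. By Proposition 2.1, the expected number of near clusters that are not fertile is at most $C\sum_ss^{2d-M}$ for every $M$. So almost surely all sufficiently large near clusters are fertile.

There are arbitrarily large near clusters. Indeed, for large $m$ the box $\Lambda_{m^2}$ contains $cm^d$ vertices $v$ for which the boxes $\Lambda_{Lm}(v)$ are disjoint. The events $\{|\mathcal C(v)|\ge m\}$ for these vertices are independent, and each has probability at least $cm^{-1/2}$. By Borel–Cantelli, one of them occurs for every large $m$.

If $\mathcal C$ is near and fertile and has size $s$, then the larger neighbor lies within distance $s^2+Ls+L$ of the origin. For large $s$ this is at most $s^{2\gamma}$, so that neighbor is near as well. We obtain an infinite chain $\mathcal C_0,\mathcal C_1,\dots$ with
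$$\log|\mathcal C_k|\ge\gamma^k,\qquad T(\mathcal C_k,\mathcal C_{k+1})\le a\big(e^{-\eta\gamma^k}\big).$$
The cluster $\mathcal C_k$ leaves $\Lambda_n$ once $\gamma^k>d\log(2n+1)$. Travel inside a cluster is free, so (2.5) gives
$$T_n\le\frac{I(n)}{\log(\kappa-12\eta)}+O(1),\tag{2.6}$$
where the error term is random but bounded in $n$.

*Lower bound.* Now put $\gamma=\kappa+\eta$. By Borel–Cantelli, there is a random $c'>0$ such that $U_b\ge p_c+c'\langle u\rangle^{-d-1}$ for every vacant bond $b$ and each of its endpoints $u$.

Consider any path from $0$ to $\Lambda_n^c$. Its $j$th vacant bond starts in $K_{j-1}$. By Proposition 2.2 that bond has weight at least $a(\exp(-\Gamma''\gamma^j))$, for a random $\Gamma''$ that does not depend on the path. The same proposition shows that the path has at least $\log_\gamma\log n-O(1)$ vacant bonds. By (2.5),
$$T_n\ge\frac{I(n)}{\log(\kappa+\eta)}-O(1).\tag{2.7}$$

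The first assertion follows from (2.6). The second follows from (2.6) and (2.7) on letting $\eta\downarrow0$ along a sequence. ∎

## 3. Pivotal bonds along an exploration: proof of Theorems 1.4 and 1.1

### 3.1. The martingale

Fix $p\in(0,1)$ and a *target* $B$, which is a set of vertices or the symbol $\infty$. For a finite vertex set $R$ and a finite bond set $E$, define
$$\Phi(R,E)=\mathbb P_p(R\leftrightarrow B\text{ by a path with no bond in }E).$$
This is increasing in $R$ and decreasing in $E$.

**Lemma 3.1** [Increments and removal].

*(a) Let $b=\{u,v\}\notin E$ with $u\in R$, and put*
$$\Delta=\Phi(R\cup\{v\},E\cup\{b\})-\Phi(R,E\cup\{b\}).$$
*Then*
$$\Phi(R,E)=\Phi(R,E\cup\{b\})+p\Delta,\qquad0\le\Delta\le\mathbb P_p(v\leftrightarrow B).$$

*(b) If every bond of $E$ touches $R$, then $\Phi(R^+,E)=\Phi(R^+,\varnothing)$.*

*Proof.* For (a), condition on the status of $b$. The number $\Delta$ is the probability that $b$ is pivotal for the connection, and this requires $v\leftrightarrow B$. For (b), note that after its last visit to $R^+$ a path uses no bond touching $R$. ∎

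An *exploration* from $(R_0,E_0)$ proceeds as follows. Given $(R_t,E_t)$, choose a bond outside $E_t$ that touches $R_t$, using only the information obtained so far. Examine it and add it to $E_t$. If it is $p$-occupied, add its other endpoint to $R_t$. Let $\zeta\le\infty$ be the first time at which no such bond remains, and freeze the process then.

By Lemma 3.1(a),
$$Z_t=\Phi(R_t,E_t)$$
is a martingale whose increments are bounded in absolute value by the corresponding $\Delta$. If $\zeta<\infty$, then $Z_\zeta$ is $1$ or $0$ according as $R_\zeta$ does or does not meet the target.

### 3.2. Proof of Theorem 1.4

It suffices to treat finite graphs. Restricting to a finite connected subgraph containing $A\cup B$ can only increase $N_p(A,B)$, and the connection probabilities converge along an exhaustion.

Fix $B$ and write $\ell(A)=-\log\mathbb P_p(A\leftrightarrow B)$. Let $\mathcal C$ be the union of the $p$-clusters of the vertices of $A$. We first show that
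$$\mathbb P_p\big(\ell(\mathcal C^+)\le\ell(A)-s\big)\ge e^{-s},\qquad0\le s\le\ell(A).\tag{3.1}$$

This is clear for $s=0$. For $s>0$, explore from $(A,\varnothing)$ and put $h=e^sZ_0\in(Z_0,1]$. Halt *just before* examining the first bond $b=\{u,v\}$, with $u\in R_t$, for which
$$\Phi(R_t\cup\{v\},E_t\cup\{b\})\ge h.$$
Up to and including the halting time we have $Z_t<h$. If we never halt, then the final value of $Z$ is smaller than $1$, and hence is $0$. Optional stopping gives $Z_0\le h\,\mathbb P_p(\text{halt})$. When we halt, $R_t\cup\{v\}\subset\mathcal C^+$, so $\Phi(\mathcal C^+,\varnothing)\ge h$. This proves (3.1).

Put $\xi=\ell(A)-\ell(\mathcal C^+)$ if $\mathcal C\cap B=\varnothing$, and $\xi=\infty$ otherwise. By (3.1) and the identity $\mathbb P_p(\xi=\infty)=e^{-\ell(A)}$, the variable $\xi$ stochastically dominates a standard exponential variable.

For $u\ge0$, let $\phi_k(u)$ be the probability that a Poisson variable with mean $u$ is at least $k$. For $u<0$, put $\phi_k(u)=0$. Each $\phi_k$ is nondecreasing. We prove by induction on $k$ that
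$$\mathbb P_p(N_p(A,B)\ge k)\le\phi_k(\ell(A))\qquad\text{for all }A.$$
The case $k=0$ is trivial.

If $N_p(A,B)\ge k+1$, then $\mathcal C\cap B=\varnothing$ and $N_p(\mathcal C^+,B)\ge k$. The event that $\mathcal C$ equals a given set $R$ depends only on bonds touching $R$. As in Lemma 3.1(b), the variable $N_p(R^+,B)$ depends only on the other bonds. The induction hypothesis therefore gives
$$\mathbb P_p(N_p(A,B)\ge k+1)\le\mathbb E_p\,\phi_k(\ell(A)-\xi)\le\int_0^{\ell(A)}\phi_k(\ell(A)-s)e^{-s}\,ds=\phi_{k+1}(\ell(A)).$$
The last equality comes from conditioning a Poisson process on its first point. ∎

### 3.3. Proof of Theorem 1.1

We use the standard polynomial lower bound on $\tau_{p_c}$, and recall its derivation. The finite-volume criterion of [11] gives
$$\sum_{n-L<|y|\le n}\tau_{p_c}(0,y)\ge c.$$
Some $y$ in this range has $\tau_{p_c}(0,y)\ge cn^{1-d}$, and by symmetry we may take $y_1=|y|$. Reflection and the Harris inequality give $\tau_{p_c}(0,2y_1e_1)\ge cn^{2-2d}$. Adding a bounded number of bonds, we get $\tau_{p_c}(0,me_1)\ge cm^{2-2d}$ for all $m\ge1$. Applying the Harris inequality once for each coordinate yields
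$$\tau_{p_c}(0,x)\ge c\langle x\rangle^{-2d(d-1)}.$$

By Theorem 1.4, $\mathbb EN_{p_c}(0,x)\le C\log(2+|x|)$. Choose a self-avoiding path attaining $N_{p_c}(0,x)$ as a function of the set of occupied bonds. Given that set, every vacant bond has mean weight $\mathbb Et_b/(1-p_c)$. The theorem follows. ∎

## 4. Reopening a fraction of the vacant bonds: proof of Theorem 1.2

In Section 3 we paid to cross every vacant bond on the boundary of the explored cluster. We now show that it is enough to cross a small random fraction of them, which is cheaper.

Assume that $t_b\le t_*$. Fix $n$, and put
$$\delta=\tfrac12\varepsilon_0n^{-d},\qquad p=p_c+\delta,\qquad\theta=\mathbb P_p(0\leftrightarrow\infty).$$
The mean-field bound [11] gives $\theta\ge c_0\delta$ for some $c_0\in(0,1]$. In this section the target is $\infty$, so every $\Delta$ in Lemma 3.1 is at most $\theta$.

### 4.1. One round

A *round* with parameter $\varepsilon\in(0,1-p)$ is an exploration in which we also record whether each examined label lies in $(p,p+\varepsilon]$. If it does, the other endpoint of the bond is placed in a waiting set $W_t$, where $W_0=\varnothing$. Define
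$$Y_t=\Phi(R_t\cup W_t,E_t)\ge Z_t.$$

**Lemma 4.1** [Waiting vertices preserve the progress made]. *For $h\ge Z_0>0$ and $w>0$,*
$$\mathbb P\big(\zeta=\infty\text{ or }Y_\zeta>h-w\big)\ge\frac{Z_0}{h+\theta}\big(1-e^{-8\varepsilon w/\theta}\big).$$

*Proof.* Let $\sigma$ be the first time that $Z_t\ge h$. The martingale stopped at $\sigma$ is bounded by $h+\theta$, and its limit is $0$ on $\{\sigma=\infty,\ \zeta<\infty\}$. Hence
$$\mathbb P(\sigma<\infty\text{ or }\zeta=\infty)\ge\frac{Z_0}{h+\theta}.\tag{4.1}$$

Apply Lemma 3.1(a) to $(R_t\cup W_t,E_t)$. If $b$ is the next bond examined, then
$$Y_{t+1}-Y_t=\Delta\big(\mathbf 1_{\{U_b\le p+\varepsilon\}}-p\big),\qquad0\le\Delta\le\theta.$$
This increment has conditional mean $\varepsilon\Delta$ and range $\Delta$. For $\lambda=8\varepsilon/\theta$, Hoeffding's lemma bounds the conditional expectation of $e^{-\lambda(Y_{t+1}-Y_t)}$ by
$$\exp\big(-\lambda\varepsilon\Delta+\lambda^2\Delta^2/8\big)\le1.$$
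So $e^{-\lambda Y_t}$ is a supermartingale.

On $\{\sigma<\infty\}$ we have $Y_\sigma\ge h$. Given the history up to $\sigma$, the event $\{\zeta<\infty,\ Y_\zeta\le h-w\}$ therefore has probability at most $e^{-\lambda w}$. Together with (4.1), this proves the lemma. ∎

### 4.2. Iteration

*Proof of Theorem 1.2(a).* We run successive rounds, starting from $(\{0\},\varnothing)$. The *value* of a state $(R,E)$ is $\Phi(R,E)$, so the initial value is $\theta$. A state of value $Z_0$ has *level* $k$ if $2^k\theta\le Z_0<2^{k+1}\theta$. From such a state we run a round with parameter
$$\varepsilon_k=\tfrac12\varepsilon_02^{-k/2}.$$
Since $c_0\delta\le\theta\le2^{-k}$ and $\delta+\varepsilon_k\le\varepsilon_0$, a bond with label at most $p+\varepsilon_k$ has weight at most
$$a_k:=a(2^{1-k/2}/c_0).$$

The round has three possible outcomes.

1. If $\zeta=\infty$, the procedure is complete.
2. If $\zeta<\infty$ and $Y_\zeta\ge Z_0$, we move to $(R_\zeta\cup W_\zeta,E_\zeta)$ and record a charge $a_k$.
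3. If $\zeta<\infty$ and $Y_\zeta<Z_0$, we move to $(R_\zeta^+,E_\zeta)$ and record a charge $t_*$.

Every examined bond touches $R_\zeta$. By Lemma 3.1(b), the new value in the third case is $\Phi(R_\zeta^+,\varnothing)\ge Z_0$. Thus the value never decreases from round to round. Unexamined labels remain independent of the past, so Lemma 4.1 applies to each round.

First take $h=3Z_0$ and $w=Z_0$ in that lemma. With conditional probability at least $\frac14(1-e^{-4\varepsilon_0})$, a round either completes the procedure or raises the level. So the expected number of rounds at each level is at most $C$. No level exceeds $\log_2(1/\theta)\le d\log_2n+C$, and the procedure is completed almost surely.

Next take $w=2^{-k/4}Z_0$ and $h=Z_0+w$. The third outcome then has conditional probability at most
$$1-\frac{1-\exp(-4\varepsilon_02^{k/4})}{1+2^{-k/4}+2^{-k}}\le C2^{-k/4}.$$
Consequently, the total charge $Q$ satisfies
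$$\mathbb EQ\le C\sum_{0\le k\le d\log_2n+C}\big(a_k+t_*2^{-k/4}\big)\le C+C\sum_{1\le k\le\log_2n}a(2^{-k}),\tag{4.2}$$
where the last step uses the monotonicity of $a$.

By induction over the rounds, every vertex reached is joined to $0$ by a path whose $p$-vacant bonds have total weight at most the charges recorded so far. The last round reaches infinitely many vertices, and hence leaves $\Lambda_n$. Therefore
$$T_n\le Q+t_*\,\#\{b\text{ touching }\Lambda_n:\ p_c<U_b\le p\}.$$
The last term has expectation at most $Cn^d\delta\le C$. With (4.2), this proves (a). ∎

*Proof of Theorem 1.2(b).* By (a) and monotone convergence, $T_\infty$ is almost surely finite for the weights $t_b\wedge1$. A subsequential limit of optimal paths is an infinite self-avoiding path from $0$ with $\sum_b(t_b\wedge1)<\infty$. Only finitely many of its bonds have $t_b>1$, so its original weight is finite too. ∎

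## 5. Finding a larger neighbor: proof of Proposition 2.1

Throughout this section $p=p_c$ and $s$ is large. We take as target a vertex $y$ with $|y|=s^3$, and put
$$\vartheta=\max_{|v|\le|y|/2}\tau_{p_c}(v,y).$$
By Assumption T, $\tau_{p_c}(v,y)\asymp\vartheta\asymp|y|^{2-d}$ for $|v|\le|y|/2$. We first show that the cheap boundary bonds of a typical cluster of size $s$ give a connection probability much larger than $\vartheta$. We then use the martingale to convert this into a large neighbor.

### 5.1. The connection probability of a cluster

Call a set $\mathcal C$ of size $s$ *regular* if $|\mathcal C\cap\Lambda_r(u)|\le s^\eta r^4$ for all $u\in\mathcal C$ and integers $r\ge1$. Apply (2.4) with a union bound over $u\in\Lambda_{Ls}$ and $r\le s$. The probability that $\mathcal C(0)$ has size $s$ and is not regular is then negligible.

**Lemma 5.1** [Capacity bound]. *If $\mathcal C\subset\Lambda_{Ls}$ is a deterministic regular set of size $s$, then*
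$$\mathbb P(\mathcal C\leftrightarrow y)\ge c\,\vartheta s^{\kappa/2-2\eta}.$$

*Proof.* For $u,v\in\mathcal C$, the tree-graph inequality [3] gives
$$\mathbb P(u\leftrightarrow y,\ v\leftrightarrow y)\le\sum_z\tau_{p_c}(u,z)\tau_{p_c}(v,z)\tau_{p_c}(z,y)\le C\vartheta\langle u-v\rangle^{4-d}.$$
Here the terms with $|z|\le|y|/2$ contribute at most $C\vartheta\langle u-v\rangle^{4-d}$. The others contribute at most $C|y|^{6-2d}\le C\vartheta|y|^{4-d}$.

By regularity, for $u\in\mathcal C$,
$$\sum_{v\in\mathcal C}\langle u-v\rangle^{4-d}\le C\sum_{r\in\{1,2,4,\dots\}}r^{4-d}\min(s^\eta r^4,s)\le Cs^{1-\kappa/2+2\eta}.$$
To see the last inequality, split the sum at $r=s^{1/4}$. It is $O(s^\eta\log s)$ for $d\ge8$, and $O(s^{1/4+\eta})$ for $d=7$.

The number of vertices of $\mathcal C$ connected to $y$ thus has mean at least $c\vartheta s$, and second moment at most $C\vartheta s^{2-\kappa/2+2\eta}$. The Cauchy–Schwarz inequality completes the proof. ∎

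Now condition on $\mathcal C(0)=\mathcal C$, where $\mathcal C$ is regular and has size $s$. Let $E_0$ be the set of bonds touching $\mathcal C$. List the bonds leaving $\mathcal C$ as $b_1,b_2,\dots$, with outer endpoints $v_1,v_2,\dots$. Their labels are independent and uniform on $(p_c,1]$, and the bonds outside $E_0$ are unaffected by the conditioning. Put
$$\xi_i=\mathbf 1_{\{U_{b_i}\le p_c+s^{-\eta}\}},\qquad S=\{v_i:\xi_i=1\}.$$

Let $q_i$ be the probability that $i$ is the first index for which $v_i$ is connected to $y$ without using $E_0$. Then $q_i\le\vartheta$. Considering the last exit of a path from $\mathcal C$ and using Lemma 5.1, we also have $\sum_iq_i\ge c\vartheta s^{\kappa/2-2\eta}$. The events defining the $q_i$ are disjoint, so
$$\Phi(S,E_0)\ge\sum_i\xi_iq_i.$$
The right side is a sum of independent variables in $[0,\vartheta]$, with mean at least $c\vartheta s^{\kappa/2-3\eta}$. By Chernoff's bound, outside an event of negligible probability,
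$$\Phi(S,E_0)\ge\vartheta s^{\kappa/2-4\eta}.\tag{5.1}$$

### 5.2. From connection probability to volume

Condition also on a set $S$ satisfying (5.1), and put
$$m=s^{\kappa-12\eta},\qquad J=\vartheta s^\eta\sqrt m=\vartheta s^{\kappa/2-5\eta}.$$
It remains to show that, outside an event of negligible probability, some vertex of $S$ lies in a cluster of size at least $m$.

Explore from $(S,E_0)$ in *stages*. Each stage starts at a vertex of $S$ that is not in a cluster already explored, and explores the cluster of that vertex. There are at most $\Omega s$ stages. We *interrupt* the whole procedure as soon as either

- (i) the current stage has examined more than $\Omega m$ bonds, or
- (ii) $Z_t$ differs by at least $J$ from its value at the start of the current stage.

All vertices encountered lie within distance $Cs^2\le|y|/2$ of the origin. Hence the increments of $Z$ are at most $\vartheta$ in absolute value.

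Let $D$ be the change in $Z$ during one stage, and let $q$ be the probability that this stage is interrupted. Probabilities and expectations in this paragraph are conditional on the earlier stages. We have $\mathbb ED=0$ and $|D|\le2J$.

If the stage is not interrupted, then it has exhausted a cluster that does not contain $y$. This only removes possible connections to $y$, so $-J<D\le0$. Since $e^u\le1+2u$ on $[0,1]$,
$$\mathbb E\big[e^{-D/(4J)};\text{ not interrupted}\big]\le1-q+\frac{\mathbb E[-D;\text{ not interrupted}]}{2J}=1-q+\frac{\mathbb E[D;\text{ interrupted}]}{2J}\le1.$$

If no stage is interrupted, the exploration ends with $Z=0$, and the changes $D$ sum to $-Z_0$. Multiplying the last bound over the stages and using (5.1), we obtain
$$\mathbb P(\text{no interruption})\le e^{-Z_0/(4J)}\le e^{-s^\eta/4}.$$

By the maximal form of Azuma's inequality, an interruption of type (ii) has probability at most
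$$2\Omega s\exp\Big(-\frac{J^2}{2(\Omega m+1)\vartheta^2}\Big)\le Cs\,e^{-cs^{2\eta}}.$$

Both bounds are negligible. Outside these two events there is an interruption of type (i). More than $\Omega m$ bonds then touch the current cluster, so it has more than $m$ vertices. It contains a vertex of $S$, and therefore $\mathcal C$ is fertile. ∎

## 6. The growth of balls: proof of Proposition 2.2

The set $K_{j+1}$ is the union of the clusters of the vertices of $K_j^+$. By induction, every $K_j$ is almost surely finite.

### 6.1. Dimensions eight and above

The event $\{K_j=K\}$ depends only on bonds touching $K$. Given this event, $K_{j+1}\setminus K$ is a union of at most $\Omega|K|$ clusters in the complement of $K$. The size of each is stochastically dominated by $|\mathcal C(0)|$.

By (2.1), $\mathbb E[|\mathcal C(0)|\wedge m]\le C\sqrt m$. Markov's inequality, applied to the sum of the truncated sizes, gives
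$$\mathbb P\big(|K_{j+1}\setminus K_j|\ge m\mid K_j\big)\le C|K_j|m^{-1/2}.$$
Take $m=j^4|K_j|^2$. By Borel–Cantelli, almost surely for all large $j$,
$$\log|K_{j+1}|\le2\log|K_j|+\log(2j^4).$$
Hence $2^{-j}\log|K_j|$ is bounded. The set $K_j$ is connected in the lattice and contains $0$, so it lies in $\Lambda_{L|K_j|}$. This proves the proposition for $d\ge8$.

### 6.2. Dimension seven

**Lemma 6.1** [Long clusters are not thin]. *The probability that $0\leftrightarrow\Lambda_r^c$ and $|\mathcal C(0)\cap\Lambda_r|\le r^{4-\eta}$ is negligible in $r$.*

*Proof.* Put $m=r^{4-\eta}$ and $p=p_c-m^{-1/2}$, with $r$ large. The event in question implies the event $\mathcal E$ that an exploration from $0$ leaves $\Lambda_r$ within $\Omega m$ steps.

The event $\mathcal E$ is determined by $\lfloor\Omega m\rfloor$ independent Bernoulli outcomes, where we add dummy outcomes if the exploration ends early. The likelihood ratio of parameter $p_c$ to parameter $p$ for these outcomes has second moment
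$$\Big(1+\frac{(p_c-p)^2}{p(1-p)}\Big)^{\lfloor\Omega m\rfloor}\le C$$
under $\mathbb P_p$. By the Cauchy–Schwarz inequality and (2.3),
$$\mathbb P_{p_c}(\mathcal E)^2\le C\,\mathbb P_p(0\leftrightarrow\Lambda_r^c)\le Cr^{d}\exp(-cr^{\eta/4}).\qquad∎$$

Put $\gamma=3/2+\eta$, and let $r$ be large. Apply Lemma 6.1 at every vertex of $\Lambda_r$. Outside an event of negligible probability, a connection from $\Lambda_r$ to $\Lambda_{r^\gamma}^c$ forces more than $r^{4-\eta}$ vertices of $\Lambda_{2r}$ to be connected to $\Lambda_{r^\gamma}^c$. By (2.2), the expected number of such vertices is at most $Cr^{7-2\gamma}$. Markov's inequality gives
$$\mathbb P\big(\Lambda_r\leftrightarrow\Lambda_{r^\gamma}^c\big)\le Cr^{7-2\gamma-(4-\eta)}=Cr^{-\eta}.$$

This is summable along powers of $2$. So almost surely there is $r_0\ge L$ such that, for every $r\ge r_0$, no occupied path joins $\Lambda_r$ to $\Lambda_{(2r)^\gamma}^c$. For such $r$, the inclusion $K_j\subset\Lambda_r$ implies $K_j^+\subset\Lambda_{2r}$, and hence $K_{j+1}\subset\Lambda_{(4r)^\gamma}$.

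Enlarge $r_0$ so that $K_0\subset\Lambda_{r_0}$, and put $r_{j+1}=(4r_j)^\gamma$. Then $K_j\subset\Lambda_{r_j}$ for all $j$, and $\gamma^{-j}\log r_j$ is bounded. This proves Proposition 2.2 for $d=7$, and completes the proof of Theorem 1.3. ∎
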